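\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{mainbis}{Theorem A$'$}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
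\newcommand{\Lb}{\overline L}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{Tsen's theorem for functions of bounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the fraction field of $\bZ_p[[t]]$, or of the completed local ring of a normal $p$-adic arithmetic surface at a closed point. We prove that, if $p$ is large in terms of $d$ alone, every form of degree $d$ in more than $d$ variables over $K$ has a nontrivial zero after a finite extension of the constants. We also prove that the field of meromorphic functions of bounded type on the complex disc has cohomological dimension one.
\end{abstract}

\maketitle

\section{Introduction}

A meromorphic function is of \emph{bounded type} if it is a quotient of two bounded analytic functions. We extend the theorems of Tsen and of Graber--Harris--Starr from algebraic curves to $p$-adic functions of bounded type, for large $p$ (Theorem \ref{A}). The main tool is a version of Hensel's lemma that lifts sections from a \emph{complete} curve with no cohomological vanishing assumption (Theorem \ref{B}). At the end of the paper we prove Tsen's theorem on division algebras for the complex disc (Theorem \ref{C}).

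\ssec{The first main theorem}

\sssec{}\label{setup}
Let $T$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$ and fraction field $L$. Let $\cC$ be a normal integral flat $T$-scheme of finite type and relative dimension one. Let $(A,\fm)$ be its completed local ring at a closed point of the special fiber, and put $K=\Frac A$. We write $K\Lb$ for a compositum of $K$ with an algebraic closure of $L$.

The ring $A[1/p]$ consists of the bounded analytic functions on the residue domain of the chosen point. In the basic example $A=\bZ_p[[t]]$, this domain is the open unit disc.

\begin{mainthm}\label{A}
For every $d\geq1$ there is an integer $p_0(d)$ with the following property. If $K$ is as above and $p>p_0(d)$, then every form of degree $d$ in more than $d$ variables over $K\Lb$ has a nontrivial zero.
\end{mainthm}

\begin{rem}
The form may be arbitrarily singular, and $p_0(d)$ depends neither on its coefficients nor on $T$ or $A$. The number of variables is optimal: for $A=T[[t]]$, the order of vanishing at $t=0$ shows that $\sum_{j=0}^{d-1}t^jx_j^d$ has no nontrivial zero.
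\end{rem}

\begin{rem}
Theorem \ref{A} falls short of the statement that $K\Lb$ is a $C_1$ field. For each degree it leaves out finitely many primes, and we give no explicit value for $p_0(d)$. Nor do we settle whether $K$ itself is $C_2$ when the residue field is algebraically closed.
\end{rem}

\sssec{}
We obtain Theorem \ref{A} from the following geometric statement.

\begin{mainbis}
Let $Y\to V$ be a smooth projective morphism of $\bQ$-schemes of finite type whose geometric fibers are rationally connected. There is an integer $p_0$ such that $Y(K\Lb)\to V(K\Lb)$ is surjective for every $K$ as in Section \ref{setup} with $p>p_0$.
\end{mainbis}

\ssec{Motivation}

\sssec{}
Tsen's theorem says that the function field of a curve over an algebraically closed field is $C_1$. In characteristic zero, every smooth projective rationally connected variety over such a field has a rational point \cite{GHS}. The proofs use the completeness of the curve, through a count of coefficients in the first case and the properness of a moduli space in the second.

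Neither is available over a two-dimensional local ring, and the results for such rings mostly concern special equations. Diagonal forms over $\mathbb C((x,y))$ are treated in \cite{CDLR}, and quadratic forms and division algebras in \cite{COP,Hu}. The patching method of \cite{HHK} applies to homogeneous spaces of rational groups. A partial result on the Kato--Kuzumaki conjecture for $\mathbb C((x,y))$ appears in \cite{Izq}. We know of no earlier result for arbitrary forms over $K\Lb$.

\sssec{}
One would like to approximate a given form over $\bZ_p[[t]]$ by an algebraic one, apply Tsen's theorem, and deform the solution. Two difficulties arise. First, algebraic functions are not dense for the supremum norm, since a power series can be transcendental modulo $p$. Second, the algebraic solution becomes a morphism only on some blow-up of $\Spec A$, over which we have no control, and its deformations along the exceptional curve can be obstructed. Our second theorem removes both difficulties.

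\ssec{The second main theorem}

\sssec{}
Let $Y$ be a smooth projective geometrically connected variety over a field $F$. Two points $y,y'\in Y(F)$ are \emph{linked} if there is a very free $F$-morphism $\gamma:\bP^1\to Y$ with $\gamma(0)=y$ and $\gamma(\infty)=y'$.

\begin{defn}
We say that $Y$ is \emph{$D$-linked} if, for every field $F'\supseteq F$, any two points of $Y(F')$ become linked over an extension of $F'$ of degree at most $D$.
\end{defn}

In characteristic zero, a single $D$ works for all members of a bounded family of rationally connected varieties (Lemma \ref{bounded}).

\begin{mainthm}\label{B}
Let $Y$ be a $D$-linked variety over $K$, with $D<p$. Let $B\to\Spec A$ be the blow-up of an $\fm$-primary ideal, and $E\subset B$ its closed fiber. Let $Z\to B$ be smooth and quasi-projective, and suppose that there is a $K$-morphism $Z_K\to Y$. If $Z\to B$ has a section over $E$, then $Y(K)\neq\emptyset$.
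\end{mainthm}

The given section need not extend to a section of $Z$ over $B$. The point we construct has new points of indeterminacy on $B$.

\sssec{}
Let $H^\infty$ be the ring of bounded holomorphic functions on the complex unit disc. For its fraction field we prove only the cohomological form of Tsen's theorem.

\begin{mainthm}\label{C}
Every finite-dimensional division algebra over $\Frac H^\infty$ is commutative. Thus $\Frac H^\infty$ has cohomological dimension one.
\end{mainthm}

\ssec{Outline of the proofs}

\sssec{}
To deduce Theorem A$'$ from Theorem \ref{B}, we make the family $Y\to V$ logarithmically smooth. We then replace a point of $V(K)$ by an algebraic point at which finitely many chosen forms take the same values up to factors in $1+\fm$. The theorem of Graber--Harris--Starr applies to the new point, and logarithmic smoothness turns the resulting section into a scheme $Z$ as in Theorem \ref{B}. This use of toroidal models follows Denef's proof of the Ax--Kochen theorem \cite{Denef}.

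\sssec{}
To prove Theorem \ref{B}, we cover $E$ by two affine open sets and lift the section over each. The two lifts disagree on the overlap, but at each point they lie on a common analytic disc in $Y$.

We show that two sections can be glued across a circle as soon as they are linked there. If $\gamma$ is the linking curve, we interpolate by $\gamma(\psi^k)$, where the function $\psi$ is small on one side of the circle and large on the other. The error tends to zero as $k\to\infty$, while the linear problem needed to correct it stays fixed. Inserting rational curves to correct an error is familiar from complex Runge approximation, see \cite{Gournay,DGX,Wu}.

The same gluing statement, applied on a projective line, shows that two points of an analytic disc are linked. This is where we use $D<p$.

\ssec{Structure of the paper}
Section \ref{s:prelim} collects the background. Section \ref{s:red} reduces Theorems \ref{A} and A$'$ to Theorem \ref{B}. The gluing statement is proved in Section \ref{s:glue} and applied to discs in Section \ref{s:disc}. Theorem \ref{B} is proved in Section \ref{s:proof}. Section \ref{s:complex}, which is independent of the rest, treats the complex disc.

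\section{Notation and preliminaries}\label{s:prelim}

\ssec{Rational curves}

\sssec{}\label{free}
Let $Y$ be a smooth projective geometrically rationally connected variety over a field $F$ of characteristic zero. A morphism $\gamma:\bP^1\to Y$ is \emph{very free} if $\gamma^*T_Y$ is ample. Let $\cR$ be the scheme of such morphisms. Since $H^1(\gamma^*T_Y(-2))=0$, the evaluation map
\[
\cR\longrightarrow Y\times Y,\qquad \gamma\longmapsto(\gamma(0),\gamma(\infty))
\]
is smooth. It is also surjective, and both facts hold in smooth projective families \cite[II.3, IV.3]{Kbook}.

\sssec{}\label{kollar}
Suppose that $F$ is complete for a nontrivial non-archimedean absolute value. Then $F$ is a large field. By theorems of Koll\'ar, two points of $Y(F)$ are $R$-equivalent, that is, joined by a chain of rational curves over $F$, if and only if they are linked; see \cite[Theorem 1.4, Remark 1.10]{K99} and \cite[Theorem 23]{K04}.

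Being linked is therefore an equivalence relation, which we write as $y\sim y'$. Its classes are open, by the smoothness of the evaluation map.

\begin{lem}\label{bounded}
Let $Y\to V$ be as in Theorem A$'$. There is an integer $D$ such that the fiber over every field-valued point of $V$ is $D$-linked.
\end{lem}

\begin{proof}
Very free curves of degree at most $e$ in the fibers form a scheme of finite type, with open image in $Y\times_VY$. These images cover $Y\times_VY$, so one of them is everything. A surjective morphism of finite type between noetherian schemes has a closed point of bounded degree in each fiber: spread out a closed point of a generic fiber and use noetherian induction.
\end{proof}

\ssec{The ring $A$}

\sssec{}\label{constants}
Let $L'\subset\Lb$ be finite over $L$. Normalizing $\cC$ after base change, and using excellence, we see that $KL'=\Frac A'$ for a ring $A'$ of the same kind over the ring of integers of $L'$. The map $A\to A'$ is local. We refer to this operation as \emph{extending the constants}.

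Let $A^h\subset A$ be the henselization of the local ring of $\cC$. Its fraction field is algebraic over the function field of $\cC$.

\begin{lem}\label{weier}
Every element of $A$ is the product of a unit and an element of $A^h$.
\end{lem}

\begin{proof}
Let $\fp\subset A$ be a prime of height one and $\fq=\fp\cap A^h$. We claim that $\fp=\fq A$.

If $\pi\notin\fp$, then $A/\fp$ is a finite $T$-module. The image of $A^h$ is a dense submodule, hence all of it. Thus $A^h/\fq=A/\fp$ is complete, which gives the claim. If $\pi\in\fp$, then $A^h/\fq$ is a one-dimensional excellent henselian local domain. Its completion is a domain, which again gives the claim.

Since $A$ is normal, a nonzero principal ideal is an intersection of symbolic powers of such primes. It is therefore extended from an ideal of $A^h$, which is principal by faithful flatness.
\end{proof}

\ssec{Analytic curves}

\sssec{}\label{spaces}
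We use adic spaces \cite{Huber}. Topological statements refer to their rank one points with the Berkovich topology, and $\cH(\xi)$ is the completed residue field at $\xi$. We consider two kinds of pairs $(\fX,g)$.

\begin{enumerate}
\item[(I)] $\fX$ is the projective line over a complete, nontrivially valued field $F$ of characteristic zero, and $g$ is a nonconstant rational function.
\item[(II)] $\fX$ is the analytic locus of $\Spa(A,A)$, where $A$ has the $\fm$-adic topology, and $F=L$. Here $g=a/b$, where $a,b\in\fm$ generate an $\fm$-primary ideal and $\pi$ is invertible on $\{|g|\geq1\}$.
\end{enumerate}

In case (II), the set $\{|g|\geq1\}$ is an ordinary affinoid curve over $L$. Let $\Gamma$ be the divisible hull of $|F^\times|$. For $r=|\pi|^{-m/n}>1$, the notation $\{|g|\leq r\}$ stands for the rational subset $\{|a^n\pi^m|\leq|b^n|\}$.

\sssec{}\label{facts}
We shall use the following standard facts.

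For $r\in\Gamma$ with $r>1$, the sets $\{|g|\leq r\}$ and $\{|g|\geq r\}$ are affinoid. Their rings are regular noetherian Tate rings of dimension at most one. Tate's acyclicity theorem and the open mapping theorem hold over them.

For $\rho>1$ outside $\Gamma$, the \emph{circle} $\{|g|=\rho\}$ is a finite set of points of type $3$. The sets $\{\rho_0\leq|g|\leq\rho_1\}$ with $\rho_0<\rho<\rho_1$ form a basis of its neighborhoods. The local ring at each of its points $\xi$ is a henselian valued field with completion $\cH(\xi)$.

The field $F(\fX)$ of meromorphic functions on $\fX$ is $F(z)$ in case (I). In case (II) it is $K$, by Grothendieck's existence theorem applied to blow-ups of $\Spec A$.

\sssec{}\label{charts}
Let $R$ be the ring of one of our affinoids, $M$ a smooth quasi-projective $R$-scheme, and $x\in M(R)$. A tubular neighborhood of the section identifies a neighborhood of $x$ in $M(R)$ with a neighborhood of zero in the finite projective module $x^*T_{M/R}$. In these charts, morphisms of schemes are given by convergent power series.

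\section{Reduction to Hensel's lemma}\label{s:red}

In this section we assume Theorem \ref{B}. We deduce Theorem A$'$ first, and then Theorem \ref{A}.

\ssec{Logarithmic models}

\sssec{}\label{toroidal}
By noetherian induction, it suffices to prove Theorem A$'$ for $V$ integral, and only for points of some dense open subset $V^\circ$.

The weak toroidalization theorem \cite[Theorem 1.1]{ADK} says that, in characteristic zero, a dominant morphism of varieties becomes a toroidal morphism between smooth varieties with strict normal crossings boundaries after projective modifications of its source and target. We apply it to a projective compactification of $Y\to V$ and spread out. For some $n$, we get a morphism
\[
f:(\cY,\Delta)\longrightarrow(\cV,G)
\]
of smooth projective $\bZ[1/n]$-schemes with relative strict normal crossings divisors, such that $f^{-1}(G)\subseteq\Delta$ and
\begin{equation}\label{logsmooth}
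T_{\cY}(-\log\Delta)\longrightarrow f^*T_{\cV}(-\log G)\quad\text{is surjective.}
\end{equation}

Choose $V^\circ$ small enough to be an open subset of $\cV_\bQ\smallsetminus G$ over which the fibers of $f$ are smooth, rationally connected, and map to those of $Y$. By Lemma \ref{bounded}, they are $D$-linked for some $D$. We take $p_0=\max(n,D)$.

\sssec{}\label{logprod}
Write $\Delta=\sum\Delta_i$. Let $B$ be a $\bZ[1/n]$-scheme and $x:B\to\cY$ a morphism. Define $\cY\langle x\rangle$ to be the $B$-scheme that classifies a point $y$ of $\cY$ together with isomorphisms
\[
y^*\cO(\Delta_i)\simeq x^*\cO(\Delta_i)
\]
respecting the canonical sections. It is quasi-projective over $B$, and $x$ defines a section of it.

If $z_i$ is a local equation of $\Delta_i$, then $\cY\langle x\rangle$ is given locally by the equations $z_i(y)=w_i\,z_i(x)$, with $w_i\in\mathbb G_m$. Their relative differentials $dz_i-z_i\,dw_i/w_i$ are linearly independent at every point. Hence $\cY\langle x\rangle$ is smooth over $B$, and its relative tangent bundle is the pullback of $T_\cY(-\log\Delta)$.

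The same construction applies to $(\cV,G)$. The pullback of each component of $G$ is a sum of components of $\Delta$, so $f$ induces a morphism
\[
\cY\langle x\rangle\longrightarrow\cV\langle f\circ x\rangle .
\]
It is smooth by \eqref{logsmooth}.

\ssec{Proof of Theorem A$'$}

\sssec{}
Let $v\in V^\circ(K\Lb)$. After extending the constants, we may assume that $v\in V^\circ(K)$. Embed $\cV$ in $\bP^l$ and choose homogeneous coordinates $v_0,\dots,v_l\in A$ for $v$. Fix a finite set $S$ of forms containing the coordinates $X_i$, together with generators of the ideals of $\cV$, of the components of $G$, and of $\cV_\bQ\smallsetminus V^\circ$.

For $s\in S$, use Lemma \ref{weier} to write $s(v)=w_sh_s$ with $w_s\in A^\times$ and $h_s\in A^h$. We view these identities as polynomial equations over $A^h$ in the unknowns $v_i$ and $w_s$. By Artin approximation \cite{Artin}, they have a solution in $A^h$ congruent to the given one modulo $\fm$. This yields a point $v'$ with coordinates in $A^h$ such that
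\begin{equation}\label{close}
s(v')\in(1+\fm)\,s(v)\qquad\text{for all }s\in S.
\end{equation}
In particular $v'$ lies in $V^\circ$.

\sssec{}
The point $v'$ is defined over the function field of a curve over $L$. By \cite{GHS}, it lifts to a point $x'\in\cY(K\Lb)$. Extending the constants preserves \eqref{close}, so we may assume that $x'\in\cY(K)$.

Since $A$ is normal, $v$, $v'$ and $x'$ extend to the punctured spectrum of $A$. They therefore extend to morphisms on the blow-up $B$ of some $\fm$-primary ideal. Let $E$ be its closed fiber.

\sssec{}
Applied to the coordinates, \eqref{close} shows that $v$ and $v'$ agree on $E$. Near the image of a point of $E$, each component $G_j$ of $G$ has a local equation of the form $s/X_i^{\deg s}$ with $s\in S$. Its pullbacks by $v$ and $v'$ are nonzero and differ by a factor in $1+\fm$.

Thus $v^*G_j=v'^*G_j$, and the resulting isomorphism $v^*\cO(G_j)\simeq v'^*\cO(G_j)$ restricts to the identity on $E$. In other words, $v$ defines a section of $\cV\langle v'\rangle\to B$ which agrees on $E$ with the section defined by $v'$. Put
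\[
Z=\cY\langle x'\rangle\times_{\cV\langle v'\rangle,\,v}B.
\]
This scheme is smooth over $B$ by Section \ref{logprod}. The point $x'$ gives a section of it over $E$, and $Z_K$ maps to the fiber $\cY_v$. Theorem \ref{B} shows that $\cY_v(K)\neq\emptyset$, and hence $Y_v(K)\neq\emptyset$. \qed

\ssec{Proof of Theorem \ref{A}}

We may assume that the form has $d+1$ variables. A smooth hypersurface of degree $d$ in $\bP^d$ is rationally connected in characteristic zero \cite[V.2.13]{Kbook}. Hogadi and Xu \cite{HX} prove that, over any field of characteristic zero, a degeneration of rationally connected varieties contains a geometrically irreducible, rationally connected subvariety defined over that field. This applies to every hypersurface of degree $d$ in $\bP^d$.

Take the generic member of an integral family of such hypersurfaces over $\bQ$, resolve the singularities of this subvariety, and spread out. By noetherian induction, the space of all such hypersurfaces is a finite union of locally closed $\bQ$-subschemes $V$, each carrying a family $Y\to V$ as in Theorem A$'$ that maps to the universal hypersurface. We apply Theorem A$'$ to these finitely many families. \qed

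\section{Gluing sections across a circle}\label{s:glue}

Let $(\fX,g)$ be as in Section \ref{spaces}, and let $Y$ be a smooth projective geometrically rationally connected variety over $F(\fX)$. A \emph{section} of $Y$ over an affinoid $U$ is a point with values in the total ring of fractions of $\cO(U)$.

\ssec{The statement}

\begin{prop}\label{glue}
Let $\rho>1$ lie outside $\Gamma$. Let $x_0$ and $x_1$ be sections of $Y$ over $\{|g|\leq r_1\}$ and $\{|g|\geq r_0\}$ respectively, where $r_0,r_1\in\Gamma$ and $1<r_0<\rho<r_1$. Suppose that $x_0(\xi)$ and $x_1(\xi)$ are linked over $\cH(\xi)$ for every $\xi$ with $|g(\xi)|=\rho$. Then $Y$ has a point over $F(\fX)$. For any $r<\rho$, this point can be chosen arbitrarily close to $x_0$ on $\{|g|\leq r\}$.
\end{prop}

\ssec{The proof}

\sssec*{Step 1}
Choose a projective model of $Y$ over the ring of the domain of $x_i$. This ring is a product of Dedekind domains, so $x_i$ extends to the model. By N\'eron's smoothening process \cite[Chapter 3]{BLR}, finitely many blow-ups in closed fibers move the section into the smooth locus. Let $\mathcal T_i$ be the pullback of the relative tangent bundle along $x_i$.

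At each point $\xi$ of the circle, the fiber of $\cR\to Y\times Y$ over $(x_0,x_1)$ is smooth over the henselian field $\cO_{\fX,\xi}$ and has a point over its completion. It therefore has a point over $\cO_{\fX,\xi}$. Spreading out, we find $\rho_0<\rho<\rho_1$ in $\Gamma$, as close to $\rho$ as we like, and a family $\gamma$ of very free curves over
\[
W=\{\rho_0\leq|g|\leq\rho_1\}
\]
with $\gamma(0)=x_0$ and $\gamma(\infty)=x_1$. We may assume that the two models are smooth and coincide over $W$.

Put $U_0=\{|g|\leq\rho_0\}$, $U_1=\{|g|\geq\rho_1\}$ and $C_i=U_i\cap W$. Choose $\psi=g^n/c$, with $c\in F^\times$, such that $|\psi|<1$ on $C_0$ and $|\psi|>1$ on $C_1$.

\sssec*{Step 2}
We look for an integer $k$ and small deformations $\tilde x_i$ of $x_i|_{U_i}$ and $\tilde\gamma$ of $\gamma$ such that
\begin{equation}\label{match}
\tilde x_i=\tilde\gamma(\psi^k)\quad\text{on }C_i,\qquad i=0,1.
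\end{equation}
In the charts of Section \ref{charts}, the triple $(\tilde x_0,\tilde\gamma,\tilde x_1)$ ranges over a neighborhood of zero in
\[
M=\mathcal T_0(U_0)\oplus(\gamma^*T_\cR)(W)\oplus\mathcal T_1(U_1).
\]
The differences of the two sides of \eqref{match} define a map $\Phi_k$ with values in
\[
N=\mathcal T_0(C_0)\oplus\mathcal T_1(C_1).
\]

Define $\Phi_\infty$ in the same way, with $\tilde\gamma(0)$ on $C_0$ and $\tilde\gamma(\infty)$ on $C_1$. Then $\Phi_\infty(0)=0$. The value $\tilde\gamma(\tau)$ is a convergent power series in $(\tilde\gamma,\tau)$ near $\tau=0$, and in $(\tilde\gamma,\tau^{-1})$ near $\tau=\infty$. Moreover $\psi^k\to0$ on $C_0$ and $\psi^{-k}\to0$ on $C_1$. Hence $\Phi_k$ tends to $\Phi_\infty$ as a power series on a fixed ball.

\sssec*{Step 3}
The differential $\ell:M\to N$ of $\Phi_\infty$ at zero is surjective and open. Indeed, the smoothness of $\cR\to Y\times Y$ gives a split surjection
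\[
(\gamma^*T_\cR)(W)\longrightarrow\mathcal T_0(W)\oplus\mathcal T_1(W).
\]
Tate's theorem on the affinoid $U_i\cup W$ shows that
\[
\mathcal T_i(U_i)\oplus\mathcal T_i(W)\longrightarrow\mathcal T_i(C_i)
\]
is surjective, and the open mapping theorem shows that it is open.

\sssec*{Step 4}
In case (I), let $I$ be a nonzero proper principal ideal of the valuation ring of $F$. In case (II), let $I=\fm$. Choose bounded open submodules $M^\circ\subset M$ and $N^\circ\subset N$ over the corresponding ring, which are $I$-adically complete and define the topologies. By Step 3, there is $j$ with $\ell(I^mM^\circ)\supseteq I^{m+j}N^\circ$ for all $m\geq0$.

Take $m_0$ large, and then $k$ large. By Step 2, we have $\Phi_k(0)\in I^{m_0+j}N^\circ$, and
\[
\Phi_k(u+u')-\Phi_k(u)-\ell(u')\in I^{m+j+1}N^\circ
\]
whenever $u\in I^{m_0}M^\circ$, $u'\in I^mM^\circ$ and $m\geq m_0$. Thus an error in $I^{m+j}N^\circ$ can be improved to one in $I^{m+j+1}N^\circ$ by a correction in $I^mM^\circ$. The corrections converge to a zero of $\Phi_k$ in $I^{m_0}M^\circ$.

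The sections $\tilde x_0$, $\tilde\gamma(\psi^k)$ and $\tilde x_1$ now glue over $\fX=U_0\cup W\cup U_1$. The ratios of their homogeneous coordinates are meromorphic functions on $\fX$, so they define a point of $Y(F(\fX))$. The approximation statement follows since $m_0$ was arbitrarily large. \qed

\section{Analytic discs and $R$-equivalence}\label{s:disc}

Throughout this section, $F$ is a complete valued field of characteristic zero and residue characteristic $p$, with countable dense value group. We fix a $D$-linked variety $Y$ over $F$, with $D<p$, and an analytic map $f$ from the open unit disc to $Y$.

\ssec{The statement}

\begin{prop}\label{disc}
For every $a\in F$ with $|a|<1$, we have $f(a)\sim f(0)$.
\end{prop}

\sssec{}
For $\rho\notin\Gamma$, let $F_\rho$ be the completion of $F(z)$ for the Gauss norm with $|z|=\rho$. It has the same residue field as $F$, and its value group is $|F^\times|\times\rho^{\bZ}$. If $H\supseteq F$ is complete and $w\in H$ has absolute value $\rho$, then $z\mapsto w$ defines an isometric embedding $F_\rho\to H$.

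\sssec{}
Call a finite extension $F(\theta)/F$, with $\theta\neq0$, \emph{elementary} if $|\theta'-\theta''|=|\theta|$ for any two distinct conjugates $\theta',\theta''$ of $\theta$. Unramified extensions are elementary, and so are extensions generated by a radical of order prime to $p$. Hence every finite tamely ramified extension is a tower of elementary ones. The compositum of an elementary extension with a larger complete field is elementary over that field.

\ssec{Descent through a tame extension}

\begin{lem}\label{descent}
Let $0<|a|<\rho<1$ with $\rho\notin\Gamma$, let $e$ be prime to $p$, and let $F'/F$ be a tower of $s\geq1$ elementary extensions. If $f(z^e)\sim f(0)$ over $F'_{\rho^{1/e}}$, then $f(a)\sim f(0)$ over $F$.
\end{lem}

\begin{proof}
We use induction on $s$, for all fields $F$ at once.

\smallskip\noindent\emph{Step 1.}
Suppose that $s=1$, so $F'=F(\theta)$. Let $P$ be the minimal polynomial of $\theta$, and put $\chi(z)=z^{\deg P}/P(z)$. Then $\chi(0)=0$ and $\chi(\infty)=1$. If $|\chi(\xi)|>1$, then $z(\xi)$ is at distance less than $|\theta|$ from a conjugate of $\theta$. By Krasner's lemma, $F'$ then embeds in $\cH(\xi)$.

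If $e=1$, put $c=a$. If $e>1$, use the density of the value group to choose $c\in F$ with $1<\rho^{1/e}/|c|<\rho/|a|$. In both cases put
\[
R=\rho^{1/e}/|c|,\qquad \varphi=c^e\chi^e+(a-c^e)\chi .
\]
Then $R>1$ and $R\notin\Gamma$. We have $\varphi(0)=0$, $\varphi(\infty)=a$, and $|a-c^e|R<\rho$. In particular $|\varphi|<1$ on $\{|\chi|\leq r_1\}$ for $r_1$ slightly larger than $R$, so $f\circ\varphi$ is a section of $Y$ there.

\smallskip\noindent\emph{Step 2.}
Let $|\chi(\xi)|=R$. Then $\varphi(\xi)=(c\chi(\xi))^e(1+\eta)$ with $|\eta|<1$. As $e$ is prime to $p$, we can write $\varphi(\xi)=w^e$ with $w\in\cH(\xi)$ and $|w|=\rho^{1/e}$. The embedding $F'_{\rho^{1/e}}\to\cH(\xi)$ defined by $w$ shows that $f(\varphi(\xi))\sim f(0)$.

Apply Proposition \ref{glue} on $\bP^1_F$, with $g=\chi$, to the section $f\circ\varphi$ and the constant section $f(0)$. We obtain an $F$-morphism $\bP^1\to Y$ whose values at $0$ and $\infty$ are arbitrarily close to $f(0)$ and $f(a)$. The classes of $\sim$ are open, so $f(a)\sim f(0)$.

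\smallskip\noindent\emph{Step 3.}
Suppose that $s>1$, and let $F''/F$ be the first step of the tower. Choose $\sigma$ with $|a|<\sigma<\rho$ outside the countable group $\Gamma\cdot\rho^{\bQ}$, and put $H=F''_\sigma$. The extension $F'H/H$ is a tower of $s-1$ elementary extensions, and the hypothesis of the lemma persists over $H$ with the same $\rho$ and $e$.

The induction hypothesis, applied to the element $z\in H$ of absolute value $\sigma$, gives $f(z)\sim f(0)$ over $F''_\sigma$. We conclude by the case $s=1$, with $(F'',\sigma,1)$ in place of $(F',\rho,e)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disc}]
We may assume that $a\neq0$. Choose $\rho\notin\Gamma$ with $|a|<\rho<1$. The points $f(z)$ and $f(0)$ of $Y(F_\rho)$ become linked over an extension of degree at most $D$. Since $D<p$, this extension is tamely ramified.

The maximal tame extension of $F_\rho$ is generated by unramified extensions, which come from $F$, and by roots of order prime to $p$ of $z$ and of elements of $F$. Our extension therefore lies in $F'_\rho(z^{1/e})$ for some finite tame $F'/F$ and some $e$ prime to $p$. This is the hypothesis of Lemma \ref{descent}.
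\end{proof}

\section{Proof of Hensel's lemma}\label{s:proof}

We now prove Theorem \ref{B}. Let $\sigma:E\to Z$ be the given section.

\ssec{Two local lifts}

\sssec{}
Let $J$ be the $\fm$-primary ideal whose blow-up is $B$, so that $J\cO_B$ is ample. The strict transform of $\{\pi=0\}$ meets the curve $E$ in a finite set $\Sigma$. For large $n$, there is $a\in J^n$ whose zero set on $E$, as a section of $J^n\cO_B$, is finite and contains $\Sigma$. After replacing $a$ by a power and $n$ by the corresponding multiple, we find $b\in J^n$ that vanishes at none of these zeros.

The sections $a,b$ generate $J^n\cO_B$. The loci $B_0$ and $B_1$ where $b$ and $a$ respectively are generators form an affine cover of $B$. Put $g=a/b$. The analytic loci of the $\fm$-adic completions of $B_0$ and $B_1$ are $\{|g|\leq1\}$ and $\{|g|\geq1\}$. Since $B_1$ misses $\Sigma$, the element $\pi$ is invertible on the latter. Thus we are in case (II) of Section \ref{spaces}.

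\sssec{}
Sections of a smooth affine scheme lift along a henselian pair \cite{Elkik}. The same holds for the quasi-projective scheme $Z|_{B_i}$: by Jouanolou's trick it carries a torsor under a vector bundle with affine total space, and $\sigma$ lifts to this torsor over the affine scheme $E\cap B_i$.

Hence $\sigma|_{E\cap B_i}$ extends to an affine \'etale $B_i$-scheme $B_i'$ which is isomorphic to $B_i$ over $E\cap B_i$. Passing to completions, we get sections $x_0$ and $x_1$ of $Z$ over $\{|g|\leq1\}$ and $\{|g|\geq1\}$ that reduce to $\sigma$.

\sssec{}
The section $x_0$ extends to $\{|g|\leq r\}$ for some $r>1$. To see this, pull back $B_0'\to B_0$ to the $L$-analytic curve $\{1\leq|g|<\infty\}$. We get a separated \'etale morphism with a section over the compact set $\{|g|=1\}$. Along this section it induces isomorphisms of completed residue fields, so it is a local isomorphism there \cite[Theorem 3.4.1]{Berk}. By compactness, the section extends to a neighborhood of $\{|g|=1\}$.

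After decreasing $r$, the extension still reduces to $\sigma$. Indeed, choose a projective closure $\overline Z$ of $Z$ over $B$. Since $E$ is proper, $\sigma(E)$ is closed in $\overline Z$. The reduction map is anticontinuous, so the analytic points of $\overline Z$ over $\{|g|\geq1\}$ that reduce into $\sigma(E)$ form an open set. This open set contains $x_0(\{|g|=1\})$.

\ssec{Conclusion}

Choose $\rho\notin\Gamma$ with $1<\rho<r$, and let $|g(\xi)|=\rho$. The field $\cH(\xi)$ has countable dense value group, since $L$ is discretely valued and $\xi$ is of type $3$. Let $\cO$ be its valuation ring. Then $x_0(\xi)$ and $x_1(\xi)$ are sections of the smooth $\cO$-scheme $Z\times_B\Spec\cO$ with the same reduction.

The residue class of a section of a smooth $\cO$-scheme is an open unit polydisc. Taking a line in it and composing with $Z_K\to Y$, we obtain an analytic map from the open unit disc to $Y_{\cH(\xi)}$ that passes through the images of both points. By Proposition \ref{disc}, these images are linked.

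This holds at every point of the circle $\{|g|=\rho\}$. Proposition \ref{glue} now gives a point of $Y(K)$, which proves Theorem \ref{B}, and with it Theorems \ref{A} and A$'$. \qed

\section{The complex disc}\label{s:complex}

\setcounter{subsection}{1}
\setcounter{subsubsection}{0}

Let $\cN=\Frac H^\infty$, and let $\mathcal M$ be the field of all meromorphic functions on the unit disc. We deduce Theorem \ref{C} from two classical results.

\begin{itemize}
\item The field of meromorphic functions on a connected open Riemann surface has trivial Brauer group (M.~Artin, see \cite{Gur}). This covers every finite extension of $\mathcal M$.
\item A real analytic function on a circle with values in positive definite Hermitian matrices equals $u^*u$, where $u$ is holomorphic and invertible on the closed disc bounded by the circle \cite{WM}.
\end{itemize}

\sssec{}
Let $Q$ be a finite-dimensional division algebra over $\cN$, of dimension $n^2$ over its center. Let $\delta$ be the degree of the center over $\cN$. The first result gives a unital homomorphism of $\cN$-algebras $\lambda:Q\to M_{n\delta}(\mathcal M)$. It suffices to find one with values in $M_{n\delta}(\cN)$. Indeed, a nonzero $Q$-module has dimension at least $n^2\delta$ over $\cN$, so this forces $n=1$.

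Choose a basis $q_1=1,q_2,\dots,q_m$ of $Q$. After multiplying $q_2,\dots,q_m$ by a common denominator, we have
\[
q_iq_j=\sum_kc_{ijk}\,q_k,\qquad c_{ijk}\in H^\infty.
\]
Let $\cO$ be the ring of holomorphic functions on the disc. The module $\sum_i\lambda(q_i)\cO^{n\delta}$ is stable under every $\lambda(q_j)$. It is free, because $\cO$ is a B\'ezout domain. Changing basis, we may assume that the matrices $\lambda_j=\lambda(q_j)$ are holomorphic.

\sssec{}
Put $H=\sum_i\lambda_i^*\lambda_i$, which is positive definite since $\lambda_1=1$. At each point of the disc and for each vector $v$, we have
\[
\|\lambda_jv\|_H^2=\sum_i\Bigl\|\sum_kc_{ijk}\lambda_kv\Bigr\|^2\leq C^2\|v\|_H^2,
\]
where $C$ depends only on the supremum norms of the $c_{ijk}$.

For $r<1$, write $H=u_r^*u_r$ on $\{|z|=r\}$ as in the second result. The holomorphic matrices $u_r\lambda_ju_r^{-1}$ have norm at most $C$ on this circle, and hence inside it. By Montel's theorem, they converge locally uniformly along some sequence $r\to1$ to matrices $\mu_j\in M_{n\delta}(H^\infty)$.

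The limits satisfy $\mu_1=1$ and $\mu_i\mu_j=\sum_kc_{ijk}\mu_k$, so they define the required homomorphism. Thus every finite extension of $\cN$ has trivial Brauer group. As $z$ is not a square in $\cN$, the cohomological dimension is exactly one. \qed

\end{document}
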